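# Néel walls are exactly one-dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** The straight Néel wall is known to minimise the two-dimensional thin-film energy to leading order as the exchange parameter $\varepsilon$ tends to zero. We prove that it is the exact and unique minimiser for all small $\varepsilon$, uniformly in the length of the wall. On a flat torus, we prove for every $\varepsilon>0$ that the minimiser in each nontrivial homotopy class is one-dimensional and unique up to translation. We also prove the conjecture of Ignat and Moser that no composite Néel wall minimises the energy in a weak external field.

## 1. Introduction

Let $M$ be the cylinder $\mathcal C_\ell=\mathbb R\times(\mathbb R/\ell\mathbb Z)$ or a flat torus. The energy of an in-plane magnetisation $m=(\cos\phi,\sin\phi)$ in a soft thin film is
$$E(m)=\frac\varepsilon2\int_M|\nabla m|^2+\frac12\int_M\big||\nabla|^{-1/2}\operatorname{div}m\big|^2 .$$
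A wall of angle $2\alpha$, with $0<\alpha<\pi$, is imposed by
$$\phi\in H^1_{\rm loc}(\mathcal C_\ell),\qquad \phi=\pm\alpha\quad\text{for }\pm x_1\ge1. \tag{1.1}$$
The *Néel wall* $\phi_0$ is the minimiser among phases depending only on $x_1$. Let $\mu=\mu_\alpha(\varepsilon)$ be its energy per unit length.

Most of the theory of Néel walls [Me, CM, DKMO, IM1, IM2, IM3] assumes that the profile is one-dimensional. Justifying this is difficult, because the problem is nonconvex and nonlocal, and no comparison principle is available.

The best previous results are asymptotic. DeSimone, Knüpfer and Otto [DKO] (for $\alpha=\pi/2$) and Ignat and Otto [IO] (for $\alpha\le\pi/2$) proved that, for a fixed period,
$$\min E=(1+o(1))\,\ell\mu\qquad(\varepsilon\to0).$$
Minimisers also converge to straight walls [IO, CIM]. These results allow minimisers to be two-dimensional for every $\varepsilon>0$. We rule this out.

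**Theorem 1.** *For every $\alpha\in(0,\pi)$ there is $\varepsilon_0(\alpha)>0$ such that, for $0<\varepsilon<\varepsilon_0$, every $\ell>0$, and every $\phi$ satisfying (1.1),*
$$E(m)\ge\ell\mu,$$
*with equality only for $\phi=\phi_0(x_1)$.*

*If $\alpha\le\pi/2$, the same holds when only $m$, rather than its phase, is prescribed for $|x_1|\ge1$. In that case, for $\alpha=\pi/2$, the mirror image $(-\cos\phi_0,\sin\phi_0)$ is the only other minimiser.*

When the walls are confined by their neighbours, as in the periodic arrays of [DKMO], no smallness assumption is needed.

**Theorem 2.** *Let $\varepsilon>0$, let $\mathbb T=\mathbb R^2/\Lambda$ be any flat torus, and let $k\in2\pi\Lambda^*\setminus\{0\}$. Among phases with $\phi-k\cdot x\in H^1(\mathbb T)$, the minimiser of $E$ is unique up to translation and depends only on $k\cdot x$. It is an array of straight $180^\circ$ walls with equal spacing $\pi/|k|$.*

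The folding idea behind Theorem 2 also applies to the model of [IM2], which includes anisotropy and an applied field $h=\cos\alpha\in[0,1)$:
$$E_h(m)=\frac12\int_{\mathbb R}\big(|m'|^2+(m_1-h)^2\big)+\frac12\|m_1-h\|_{\dot H^{1/2}}^2 .$$
Let $\mathcal E_h(D)$ be the infimum of $E_h$ at winding number $D$. Set $\mu_+=\mathcal E_h(\alpha/\pi)$ and $\mu_-=\mathcal E_h(1-\alpha/\pi)$. Every admissible $D>0$ has the form
$$D=N_+\frac\alpha\pi+N_-\Big(1-\frac\alpha\pi\Big),\qquad N_\pm\in\mathbb N_0,\quad|N_+-N_-|\le1 .$$
Nonattainment was known for $D=1$ [IM2], and for $D\in\mathbb N+\{0,\alpha/\pi\}$ when $h$ is close to $1$ [IM3].

**Theorem 3.** *There is $h_0>0$ such that, for $0\le h\le h_0$ and $N_++N_-\ge2$, we have $\mathcal E_h(D)=N_+\mu_++N_-\mu_-$, and the infimum is not attained.*

This proves Conjecture 3 of [IM2], with a threshold independent of the winding number. It also proves Conjecture 1 of [IM2] for $h\le h_0$. We do not settle the rest of Conjecture 1, the two-dimensional problem with anisotropy, or Theorem 1 for all $\varepsilon$.

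**Method.** Following [DKO], we test $\operatorname{div}m$ against a function adapted to an orbit of $m^\perp$. We then use the curves parallel to a closed orbit, as Makai, Pólya and Payne–Weinberger [PW] did for isoperimetric problems. The main new observation is inequality (3.1): the flux of $m$ through these curves controls the exchange energy with exactly the one-dimensional nonlinear weight.

## 2. Closed orbits and parallel curves

Write $v^\perp=(-v_2,v_1)$ and $\sigma=\operatorname{div}m=m^\perp\cdot\nabla\phi$. The trace inequality gives, for every $\zeta(x,z)$ of finite Dirichlet energy on $M\times(0,\infty)$,
$$\frac12\int_M\big||\nabla|^{-1/2}\sigma\big|^2\ge-\int_M\sigma\,\zeta(\cdot,0)-\frac12\int_{M\times(0,\infty)}|\nabla\zeta|^2. \tag{2.1}$$
Equality holds exactly when $\zeta$ is harmonic and $\zeta_z(\cdot,0)=\sigma$.

Minimisers in Theorems 1 and 2 exist by the direct method. They solve
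$$-\varepsilon\Delta\phi=m^\perp\cdot\nabla|\nabla|^{-1}\sigma .$$
On the torus they are smooth by bootstrapping. On the strip $S=\{|x_1|<1\}$ we first get $\phi\in H^2(S)$, so $\sigma\in H^{1/3}(\mathcal C_\ell)$. The right-hand side then lies in $L^3$, and $\phi\in W^{2,3}(S)\subset C^1(\overline S)$.

A *loop* is an embedded, noncontractible, closed $C^1$ curve $\Gamma\subset\mathcal C_\ell$. Let $n=(\cos\theta,\sin\theta)$ be its unit normal, pointing into the component that contains the end $x_1=+\infty$. Then $\int_\Gamma n_1=\ell$. Hence $|\Gamma|\ge\ell$, with equality only for the circles $x_1=\text{const}$.

We fix the branch of $\theta$ by Hopf's secant construction. Lift $\Gamma$ to an arclength parametrised curve $\gamma$ with $\gamma(t+|\Gamma|)=\gamma(t)+\ell e_2$. The secants $\gamma(t')-\gamma(t)$, $t<t'$, have a unique continuous angle $\Theta(t,t')$, measured from $e_2$, with $\Theta(t,t+|\Gamma|)=0$. Put $\theta(t)=\Theta(t,t^+)$.

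This function is periodic and depends continuously on the loop in $C^1$. It vanishes at leftmost and rightmost points. Indeed, at such a point the forward secants have angles in one of $[0,\pi]$ and $[-\pi,0]$, and the backward secants have angles in the other.

Since $m^\perp\cdot n=-\sin(\phi-\theta)$, we can assign an *index* to two kinds of loop:

- If $\phi-\theta\equiv j\pi$ with $j\in\mathbb Z$, the loop is a closed orbit of $m^\perp$ and $m=(-1)^jn$ on it. Its index is $j$.
- If $\phi-\theta$ takes values in $(j\pi,(j+1)\pi)$, the loop is transversal to $m^\perp$. Its index is $j+\frac12$.

The next lemma is a version of Kneser's argument [K].

**Lemma 4.** *Let $\phi$ be $C^1$ on the closed annulus between two disjoint loops. Suppose that $\phi-\theta$ equals a constant $c_-$ on the left loop and a constant $c_+$ on the right loop. If $j\in\mathbb Z$ and $c_-<j\pi<c_+$, then the interior contains a closed orbit of index $j$.*

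*Proof.* Since $m^\perp$ has no zeros, every closed orbit is a loop. By the Poincaré–Bendixson theorem, a nonclosed orbit either leaves through a transversal boundary or spirals towards a closed orbit. Both properties persist for nearby orbits. Thus the closed orbits and the two boundary loops form an ordered family with closed union, on which the index is locally constant.

Suppose no member has index $j$. Then two consecutive members have indices $<j$ and $>j$, respectively. Next to each of them, on the side facing the other, choose a $C^1$-close transversal loop. For a closed orbit, this is obtained by closing up one turn of a neighbouring spiral. The two new indices are still $<j$ and $>j$.

There is no closed orbit between the two transversals. By Poincaré–Bendixson, the flow therefore carries one onto the other through transversal loops. The index is constant along this isotopy, which is a contradiction. ∎

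**Lemma 5.** *Let $\Gamma$ be a $C^2$ loop of length $L$, and let $d$ be the signed distance to $\Gamma$, positive on the right. Then $\mathcal H^1(\{d=t\})\le L$ for a.e. $t\in\mathbb R$. For integrable $g\ge0$,*
$$\int_{\{d>0\}}g(d)\le L\int_0^\infty g,\qquad \int_{\{d>0\}}g(d)(1-\partial_1d)\le(L-\ell)\int_0^\infty g. \tag{2.2}$$

*Proof.* We use a classical theorem [N, H]: in a bounded, simply connected planar $C^2$ domain, almost every level set of the distance to the boundary is no longer than the boundary.

Apply it to a domain bounded by $j$ periods of the lifted loop, a distant vertical segment of length $j\ell$, and two connecting arcs of bounded length. For a.e. $t$ in a given bounded range, this gives
$$(j-C)\big(\mathcal H^1(\{d=t\})+\ell\big)\le j(L+\ell)+C.$$
Let $j\to\infty$. The first inequality in (2.2) now follows from the coarea formula. The second follows because integration along horizontal lines gives $\int_{\{d>0\}}g(d)\,\partial_1d=\ell\int_0^\infty g$. ∎

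## 3. Proof of Theorem 2

Rotating $x$ and $m$ together, we may assume $k=|k|e_1$. Then $\Lambda$ has a basis $(0,\ell)$, $(P,P')$ with $|k|P=2\pi N$ and $N\in\mathbb N$. Let $\phi$ be a minimiser. It is single-valued on $\mathcal C_\ell$.

**Step 1: closed orbits.** Truncate $\phi$ smoothly at large positive and negative levels. Lemma 4 gives a closed orbit $\Gamma_0$ of index $0$ for the truncation. Its leftmost and rightmost points lie in the bounded set $\{\phi=0\}$. If the truncation levels are large enough, $\Gamma_0$ is therefore an orbit for $\phi$ itself.

Its translate $\Gamma_{2N}$ by $(P,P')$ has index $2N$ and lies to its right. The annulus between them is a fundamental domain for $\mathbb T$. Repeated use of Lemma 4 gives closed orbits $\Gamma_1,\dots,\Gamma_{2N-1}$ in this annulus, ordered from left to right, with $\Gamma_j$ of index $j$.

Let $\Gamma\subset\mathbb T$ be the union of these $2N$ orbits, let $L\ge2N\ell$ be its length, and let $d=\operatorname{dist}(\cdot,\Gamma)$. Put $\iota=(-1)^j$ between $\Gamma_j$ and $\Gamma_{j+1}$. Then $\iota m=\nabla d$ on both sides of $\Gamma$. By Lemma 5, $\mathcal H^1(\{d=t\})\le2L$ for a.e. $t$.

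Define
$$s(x)=\frac{|\{y:d(y)<d(x)\}|}{2L},\qquad w=\frac{|\mathbb T|}{2L}\le w_0:=\frac P{4N}.$$
Then $|\nabla s|\le1$, and $s$ pushes area forward to $2L\,ds$ on $(0,w)$. Let $\langle g\rangle(s)$ denote the conditional average of $g$ given $s$, so that
$$\int_{\mathbb T}g\,\eta(s)=2L\int_0^w\langle g\rangle\,\eta .$$

**Step 2: exchange energy.** Set $u=\langle\iota m\cdot\nabla s\rangle$. For Lipschitz $\eta$, the divergence theorem gives
$$\int_0^w\langle\iota\sigma\rangle\,\eta=-\eta(0)-\int_0^wu\,\eta'.$$
Thus $u\in H^1(0,w)$, with $u'=\langle\iota\sigma\rangle$, $u(0)=1$ and $u(w)=0$.

Since $\nabla\phi$ is periodic and curl-free, $\int_{\mathbb T}\nabla\phi\cdot\nabla^\perp(\eta(s))=0$. Hence $\langle\nabla\phi\cdot\nabla^\perp s\rangle=0$, and we may write
$$u'=\big\langle\nabla\phi\cdot(\iota m-u\nabla s)^\perp\big\rangle .$$
Now $\langle|\iota m-u\nabla s|^2\rangle\le1-2u^2+u^2$. The Cauchy–Schwarz inequality yields
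$$(u')^2\le(1-u^2)\,\langle|\nabla\phi|^2\rangle. \tag{3.1}$$

**Step 3: stray field.** Expand $u=\sum_{j\ge0}c_j\cos(\xi_js)$, where $\xi_j=(j+\frac12)\pi/w$. Set
$$U(s,z)=\sum_jc_j\sin(\xi_js)\,e^{-\xi_jz},\qquad\zeta=\iota\,U(s,z).$$
The function $\zeta$ has no jump across $\Gamma$, because $U(0,z)=0$. Using $|\nabla s|\le1$, we find
$$\int|\nabla\zeta|^2\le Lw\sum_j\xi_jc_j^2=-\int_{\mathbb T}\sigma\,\zeta(\cdot,0).$$
By (2.1) and (3.1), with the convention $0/0=0$,
$$E(m)\ge2L\,I_w(u),\qquad I_w(u):=\frac\varepsilon2\int_0^w\frac{(u')^2}{1-u^2}+\frac\pi4\sum_j\Big(j+\frac12\Big)c_j^2 .$$

The functional $I_w$ is strictly convex. By scaling, its minimum subject to $u(0)=1$ and $u(w)=0$ is nonincreasing in $w$. Let $u_*$ be its minimiser for $w=w_0$. Then
$$E(m)\ge4N\ell\,I_{w_0}(u_*).$$
Equality holds for the one-dimensional phase $\phi_*=\arccos u_*$, extended by $\phi_*(-x)=-\phi_*(x)$ and $\phi_*(2w_0-x)=\pi-\phi_*(x)$. Hence $\phi_*$ is a minimiser, and all the inequalities above are equalities for $\phi$.

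**Step 4: uniqueness.** Equality forces $L=2N\ell$, so the $\Gamma_j$ are straight. It also forces $u=u_*$. Since $\int U_s^2\,dz>0$ for a.e. $s$, it forces $|\nabla s|=1$ a.e., so the $\Gamma_j$ are equally spaced. Translate $\Gamma_0$ to $\{x_1=0\}$.

We now have $u'=\langle\iota\,\partial_1m_1\rangle$ and $\langle m_2^2\rangle\le1-u^2$. Thus (3.1) holds with $\partial_1\phi$ in place of $\nabla\phi$, and equality forces $\partial_2\phi=0$. Equality in (2.1) gives $m_1=\cos\phi_*$.

Both $\phi$ and $\phi_*$ therefore solve $-\varepsilon\psi''=(|\partial_1|m_1)\sin\psi$, with $\psi(0)=0$ and $\psi'(0)^2=-m_1''(0)$. So $\phi=\pm\phi_*$, and the winding number selects the plus sign. ∎

## 4. Estimates for the one-dimensional wall

Fix $\alpha\in(0,\pi)$, and put $h=\cos\alpha$ and $\lambda=1/\log(1/\varepsilon)$. In Sections 4 and 5, constants depend only on $\alpha$ and on any indicated subscripts. They never depend on $\ell$.

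The one-dimensional energy is strictly convex in $u=\cos\phi$. Let $u$ minimise it subject to $u(0)=1$ and $u=h$ outside $(-1,1)$. Truncation and symmetric rearrangement show that $f=u-h$ is nonnegative, even and nonincreasing in $|x|$. They also show that $\phi_0=\operatorname{sgn}(x)\arccos u$ minimises among all one-dimensional phases.

We use the main theorem of [IM1], for one wall at the origin. It states that there is a constant $\mathbb W=\mathbb W(\alpha)$ such that
$$\mu=\frac{\pi(1-h)^2}{2\mathcal L}+\frac{\mathbb W+o(1)}{\mathcal L^2},\qquad\mathcal L=\log\frac1{\varepsilon\log(1/\varepsilon)}. \tag{4.1}$$

Let $V(x,z)$ be the Poisson extension of $f$, and let
$$U(x,z)=\frac1\pi\int\frac{(x-y)f(y)}{(x-y)^2+z^2}\,dy$$
be its conjugate. Then $U$ is odd in $x$, and $U_z=V_x$, $U_x=-V_z$.

The Euler–Lagrange equation is $\varepsilon\phi_0''=-U_x(\cdot,0)\sin\phi_0$. Its solution belongs to $H^2(-1,1)$ and is smooth in the interior. Uniqueness for ODEs gives $\phi_0'(0)>0$. On $(0,1]$ define
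$$a=\frac{\phi_0'}{\sin\phi_0},\qquad b=a\cos\phi_0,$$
and set
$$A=\frac\varepsilon2\int_0^1(\phi_0')^2,\qquad\Pi=\varepsilon a(1)+U(1,0).$$
Then $a(x)\sim1/x$ as $x\to0$, and the equation becomes
$$U(x,0)+\varepsilon a(x)=\Pi+\varepsilon\int_x^1ab. \tag{4.2}$$
Write $Q=(0,\infty)^2$.

**Lemma 6.** *Fix $r\in(0,\frac12)$. Fix also a Lipschitz function $\eta\ge0$ with compact support in $\overline Q\setminus\{0\}$ and with $\eta(1,0)=0$. For sufficiently small $\varepsilon$:*

*(a) $c\lambda^2\le A\le C\lambda^2$, and $\Pi=\mu/(1-h)+O(\lambda^2)$.*

*(b) $\varepsilon\int_r^1a^2\le C_r\sqrt\varepsilon$, and $\varepsilon a^2\le C_r\lambda^2$ on $[r,1]$.*

*(c) $\int_{Q\setminus B_{2r}}|\nabla U|^2\le C\lambda^2\log(1/r)$.*

*(d) $\int_Q\eta^2|\nabla^2U|^2\le C_\eta\lambda^2$.*

*Proof.* (a) Using $\phi_0$ as a competitor for the parameters $2\varepsilon$ and $\varepsilon/2$ gives
$$\tfrac12\big(\mu(2\varepsilon)-\mu(\varepsilon)\big)\le A\le\mu(\varepsilon)-\mu(\varepsilon/2).$$
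The bounds on $A$ follow from (4.1). Multiplying (4.2) by $-f'$ and integrating gives
$$\mu-2A=\int_Q|\nabla U|^2=(1-h)\Pi-\varepsilon\int_0^1\frac{(\phi_0')^2}{1+u}.$$
Since $u\ge h>-1$, this proves (a).

(b), (c) The equation gives
$$\frac\varepsilon2\big((\phi_0')^2\big)'(x)=\frac{f'(x)}\pi\,\mathrm{PV}\!\int\frac{f'(y)}{x-y}\,dy .$$
Multiply by $x$ and integrate over $(-1,1)$. By symmetrisation, the right-hand side becomes $\frac1{2\pi}(\int f')^2=0$. Thus $\frac\varepsilon2\phi_0'(1)^2=A$. Integrating the original identity over $(x,1)$ now gives, for $0<x<1$,
$$\frac\varepsilon2\phi_0'(x)^2=A+\frac1\pi\int_x^1\!\int_{-1}^x\frac{|f'(t)|\,f'(y)}{t-y}\,dy\,dt\le A+\frac{f(x)^2}{2\pi x}. \tag{4.3}$$
For the inequality, pair $y$ with $-y$ to see that the part $|y|<x$ is nonpositive.

Since $\|f\|_2^2\le C\mu\to0$ and $f$ is monotone, $\sin\phi_0\ge c$ on $[r,1]$. By (4.3), $\phi_0'\le C_r\varepsilon^{-1/2}$ there. As $\int_0^1\phi_0'=\alpha$, the first bound in (b) follows. Then (4.2) gives $U(x,0)\le C\lambda$ on $[r,1]$. For $x\ge1$, the formula for $U$ shows that $xU(x,0)$ is decreasing.

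Use polar coordinates $(\rho,\vartheta)$. The function $U_\vartheta=\rho V_\rho$ is the Poisson extension of $xf'\le0$. Hence, on $Q\setminus B_r$,
$$0\le U\le U(\rho,0)\le C\lambda\min(1,1/\rho).$$
Moreover, $V\ge f(r)/2$ on the semicircle of radius $r$, where the harmonic measure of $(-r,r)$ equals $\frac12$. Therefore
$$\frac\pi4f(r)\le\int_0^{\pi/2}V|_{\rho=r}\,d\vartheta=\int_r^\infty U(x,0)\,\frac{dx}x\le C\lambda\log\frac1r .$$
Together with (4.3), this completes (b).

Let $\psi$ be a radial cutoff that vanishes on $B_r$ and equals $1$ outside $B_{2r}$, with $|\nabla\psi|\le 2/r$. Then
$$\int_Q|\nabla(\psi U)|^2=\int_QU^2|\nabla\psi|^2-\int_0^1\psi^2Uf'\le C\lambda^2+C\lambda f(r),$$
which proves (c).

(d) We follow the $H^2$ computation of [IM1, IM2]. By approximation, assume that $\eta$ vanishes near $(1,0)$. The harmonic function $v=U_z$ vanishes on $x=0$ and has trace $f'$ on $z=0$. On $(0,1)\times\{0\}$ it satisfies $v_z=\varepsilon(\phi_0''/\sin\phi_0)'$. Integration by parts gives
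$$\begin{aligned}&\int_Q|\nabla(\eta v)|^2-\int_Qv^2|\nabla\eta|^2\\&\quad=-\varepsilon\int_0^1\Big(\eta^2(\phi_0'')^2+2\eta\eta'\phi_0'\phi_0''+\frac{\eta^2(\phi_0')^4}{3\sin^2\phi_0}-\frac23\eta\eta'(\phi_0')^3\cot\phi_0\Big)\\&\quad\le\frac43\,\varepsilon\int_0^1(\eta')^2(\phi_0')^2 .\end{aligned}$$
Now use (a), (c) and $|\nabla^2U|^2=2|\nabla v|^2$. ∎

## 5. Proof of Theorem 1

Let $\phi$ be a minimiser. Lemma 4 gives a closed orbit $\Gamma\subset\{|x_1|<1\}$ of index $0$, so $m=n$ on $\Gamma$. Let $L=|\Gamma|$. We shall prove
$$E(m)\ge\ell\mu+c\lambda(L-\ell)+c\lambda^2\int_\Gamma x_1^2. \tag{5.1}$$
Let $d$ be the signed distance to $\Gamma$. We work on $\Omega=\{d>0\}$. The other side is treated through the symmetry $(x_1,\phi)\mapsto(-x_1,-\phi)$.

### Step 1: the test potential

We dilate $U$ to fit the local distance from $\Gamma$ to the edge of the strip, leaving its core unchanged.

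Let $K\ge10$ be a constant, to be fixed in Step 5. Choose a smooth $\kappa:\mathbb R\to[0,1]$ supported in $(-K,K)$, equal to $1$ near $0$, with $|\kappa'|\le3/K$. For $W\in[\frac14,2]$, the map
$$\Phi_W(X)=W^{\kappa(\log|X|)}X$$
is a diffeomorphism of $\overline Q$. It is the identity outside $\mathcal A=\{e^{-K}\le|X|\le e^K\}$. Set
$$Z(t,z;W)=U\big(\Phi_W^{-1}(t,z)\big),\qquad\rho(t,W)=|\Phi_W^{-1}(t,0)|.$$
Then $\rho(t,W)=t$ for $t\le e^{-K}$, and $\rho(W,W)=1$.

On $\Omega$ define
$$W(x)=\max\{d+1-x_1,\tfrac14\},\qquad s=\min\{\rho(d,W),1\},\qquad\zeta=Z(d,z;W).$$
We have $W<2$, since the leftward horizontal ray from $x$ meets $\Gamma$. Also $s<1$ wherever $x_1<1$, and $s=1$ for $x_1\ge2$.

Put $\nu=1-\partial_1d\ge0$ and $\chi=\mathbf 1_{\{W>1/4\}}$. Then, almost everywhere,
$$\partial_1W=-\chi\nu,\qquad\nabla d\cdot\nabla W=\chi\nu,\qquad|\nabla W|^2=2\chi\nu. \tag{5.2}$$

Since $f$ is Lipschitz with compact support, $\nabla U$ grows at most logarithmically as $z\to0$ and decays quadratically at infinity. Thus $\int_0^\infty|\nabla Z|^2dz$ is bounded in $(t,W)$, and $\zeta$ has finite energy. Moreover, $\zeta=0$ above $\Gamma$.

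We may therefore glue $\zeta$ to the negative of the corresponding function on the left. By (2.1), $E(m)\ge E^++E^-$, where
$$E^+=\frac\varepsilon2\int_\Omega|\nabla\phi|^2-\int_\Omega\sigma\,U(s,0)-\frac12\int_{\Omega\times(0,\infty)}|\nabla\zeta|^2$$
and $E^-$ is the analogous quantity on the left.

### Step 2: calibration

Let $0<\delta<e^{-K}$. On $\{\delta<s<1\}$ set $\xi=\big(b(s)\nabla s-a(s)m\big)^\perp$. The inequality $|\nabla\phi-\xi|^2\ge0$ reads
$$\tfrac12|\nabla\phi|^2\ge-a\sigma+b\,\nabla\phi\cdot\nabla^\perp s+ab\,m\cdot\nabla s-\tfrac12\big(a^2+b^2|\nabla s|^2\big). \tag{5.3}$$
The second term on the right integrates to zero, as in Section 3.

Let $g(s)=U(s,0)+\varepsilon a(\max\{s,\delta\})$. The divergence theorem gives
$$-\int_\Omega\sigma\,g(s)=L\varepsilon a(\delta)-h\ell\,\Pi+\int_\Omega g'(s)\,m\cdot\nabla s.$$
By (4.2), $g'=-\varepsilon ab$ on $(\delta,1)$. So the terms containing $m\cdot\nabla s$ cancel there.

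The contributions from $\{0<d<\delta\}$ vanish as $\delta\to0$. In particular, $a(\delta)\int_{\{0<d<\delta\}}\sigma\to0$. This is because $\sigma$ is continuous near $\Gamma$, and on $\Gamma$ it is the tangential derivative of $\phi$, whose integral is zero.

Define
$$\begin{aligned}G(t,W)&=\frac12\int_0^\infty(Z_t^2+Z_z^2)\,dz+\frac\varepsilon2\big(a(\rho)^2+b(\rho)^2\rho_t^2\big)\mathbf 1_{t<W},\\ H(t,W)&=\int_0^\infty Z_W(Z_t+Z_W)\,dz+\varepsilon\,b(\rho)^2\rho_W(\rho_t+\rho_W)\mathbf 1_{t<W}.\end{aligned}$$
Expanding $|\nabla\zeta|^2$ and $|\nabla s|^2$ by (5.2), we obtain
$$E^+\ge\lim_{\delta\to0}\Big(L\varepsilon a(\delta)-\int_{\{d>\delta\}}G(d,W)\Big)-h\ell\,\Pi-\int_\Omega\chi\nu\,H(d,W). \tag{5.4}$$
For $\phi=\phi_0(x_1)$ and $\Gamma=\{x_1=0\}$, every step is an equality. Hence
$$\lim_{\delta\to0}\Big(\varepsilon a(\delta)-\int_\delta^\infty G(t,1)\,dt\Big)=\frac\mu2+h\Pi. \tag{5.5}$$

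### Step 3: reduction to an integral over the orbit

Put
$$G_1(t,W)=G(t,W)-G(t,1),\qquad\mathcal G(t,W)=\int_t^\infty G_1(t',W)\,dt',\qquad J(W)=\mathcal G(0,W).$$
The function $\mathcal G$ is Lipschitz and vanishes for $t\ge e^K$. It is $C^1$ away from the lines $t=1$ and $t=W$, whose preimages in $\Omega$ are null sets. Integrating $\partial_1[\mathcal G(d,W)]$ over $\Omega$ gives
$$\int_\Omega G_1=\int_\Gamma J(W)\,n_1+\int_\Omega\nu\,(G_1-\chi\mathcal G_W).$$
Apply (2.2) to $G(\cdot,1)\ge0$, and use (5.4) and (5.5). We get
$$E^+\ge\frac{\ell\mu}2+(L-\ell)\Big(\frac\mu2+h\Pi\Big)-\int_\Gamma J(W)\,n_1-\int_\Omega\nu\,\mathcal R, \tag{5.6}$$
where $\mathcal R=G_1+\chi(H-\mathcal G_W)$.

### Step 4: the remainder

We claim that
$$\int_\Omega\nu\,\mathcal R\le C_K\lambda^2(L-\ell). \tag{5.7}$$
Where $\chi=0$, we have $\mathcal R=G_1(d,\frac14)$. Lemma 6(b),(c) gives $\int|G_1(t,\frac14)|\,dt\le C_K\lambda^2$, so (2.2) handles this part.

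The function $G_1+H-\mathcal G_W$ vanishes for $t>e^K$. By (2.2), it remains to bound it above by $C_K\lambda^2$, uniformly in $t$ and $W$.

*Exchange terms.* Their contributions to $G_1$ and $H$ are bounded by $C_K\sup_{[e^{-K},1]}\varepsilon a^2\le C_K\lambda^2$. Regard $q=1/\rho_t$ as a function of $(\rho,W)$. For $t<W$, the exchange part of $\int_t^\infty G$ is
$$\frac\varepsilon2\int_{\rho(t,W)}^1\big(a^2q+b^2/q\big)\,d\rho.$$
Its $W$-derivative obeys the same bound.

*Stray-field terms.* Let $v=(\partial_W\Phi_W)\circ\Phi_W^{-1}$. This is a smooth vector field supported in $\mathcal A$, with
$$Z_W=-v\cdot\nabla Z,\qquad v(W,0)=e_1.$$
Change variables by $\Phi_W$ and then differentiate. This gives
$$\partial_W\,\frac12\int_{\{t'>t\}}|\nabla Z|^2=\frac12\int_{\{t'=t\}}v_1|\nabla Z|^2\,dz+\int_{\{t'>t\}}\Big(\frac12|\nabla Z|^2\operatorname{div}v-\nabla Z\cdot Dv\,\nabla Z\Big).$$
The last integral is $O_K(\lambda^2)$ by Lemma 6(c). Write $\mathcal A_t=\{z:(t,z)\in\mathcal A\}$. The stray-field part of $G_1+H-\mathcal G_W$ is then at most
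$$\int_{\mathcal A_t}\Big(\frac12(1-v_1)|\nabla Z|^2-(v\cdot\nabla Z)\,(e_1-v)\cdot\nabla Z\Big)dz+C_K\lambda^2.$$

Choose $\eta$ as in Lemma 6, with $\eta(X)=|X-(1,0)|$ on $\mathcal A$, and put $\tilde\eta=\eta\circ\Phi_W^{-1}$. Then $|e_1-v|\le C_K\tilde\eta$ on $\mathcal A$. By Lemma 6(c),(d),
$$\sup_t\int_0^\infty\tilde\eta\,|\nabla Z|^2dz\le\int_Q\big(|\nabla\tilde\eta||\nabla Z|^2+2\tilde\eta\,|\nabla Z||\nabla^2Z|\big)\le C_K\lambda^2.$$
This proves (5.7).

### Step 5: the cost of leaving the centre

Write $\omega=\log W$, $\tau=\log|X|$ and $p=1+\omega\kappa'(\tau)$. Then $p\in[\frac12,\frac32]$ and $q=e^{\omega\kappa}p$. In the coordinates $(\tau,\vartheta)$,
$$J=\frac12\iint\big(U_\tau^2(p^{-1}-1)+U_\vartheta^2(p-1)\big)\,d\tau\,d\vartheta+\frac\varepsilon2\int_0^1\big(a^2(q-1)+b^2(q^{-1}-1)\big)\,d\rho.$$
Lemma 6(b),(c) gives
$$|\partial_\omega^2J|\le CK^{-1}\lambda^2+C_K\sqrt\varepsilon.$$
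By Lemma 6(a), we can fix $K$ and then take $\varepsilon$ small so that $|\partial_\omega^2J|\le A/5$.

To find the first derivative, let $W$ be a constant near $1$. Inequality (5.6) uses only the right side of the orbit. It therefore applies to the phase $\phi_0((x_1-1+W)/W)$ with $\Gamma=\{x_1=1-W\}$, and gives $E^+\ge\ell(\mu/2-J(W))$.

On the other hand, apply (2.1) to the odd reflection of $\zeta$. It shows that $E^+$ is at most half the energy of this dilated wall, which is $\ell(\mu/2-A+A/W)$.

Thus $J(W)\ge A(1-1/W)$, with equality at $W=1$. So $\partial_\omega J=A$ at $\omega=0$. Taylor's formula now gives
$$J\le A\big(\omega+\omega^2/10\big),\qquad|J|\le C\lambda^2.$$

On $\Gamma$, the widths used on the two sides are $W^\pm=\max\{1\mp x_1,\frac14\}$. We claim that
$$J(W^+)+J(W^-)\le-c\lambda^2x_1^2.$$
For $|x_1|\le\frac34$, use $\omega\le W-1-\omega^2/8$ and $W^++W^-=2$. For $|x_1|>\frac34$, the sum is at most $A(-\log2+\frac12\log^22)<-0.4A$. This proves the claim.

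Since $\int_\Gamma(1-n_1)=L-\ell$, it follows that
$$-\int_\Gamma\big(J(W^+)+J(W^-)\big)n_1\ge c\lambda^2\int_\Gamma x_1^2-C\lambda^2(L-\ell). \tag{5.8}$$

### Step 6: conclusion

By Lemma 6(a) and (4.1),
$$\mu+2h\Pi=\frac{1+h}{1-h}\,\mu+O(\lambda^2)=\Big(\frac\pi2\sin^2\alpha+o(1)\Big)\lambda.$$
Add (5.6) for the two sides and use (5.7) and (5.8). For small $\varepsilon$ this proves (5.1), with constants independent of $\ell$.

A minimiser has $E(m)\le\ell\mu$. So (5.1) forces $\Gamma=\{x_1=0\}$, and equality holds in (5.3). Thus $\partial_1\phi=a(x_1)\sin\phi$ for $0<x_1<1$, with $\phi(1,x_2)=\alpha$. Uniqueness for ODEs gives $\phi=\phi_0$ on the right, and the same argument applies on the left.

Finally, suppose that only $m$ is prescribed. It has a phase equal to $-\alpha$ on the left and to $\alpha+2\pi j$ on the right, for some $j\in\mathbb Z$.

If $j\ge1$, the proof above applies unchanged. Equality is impossible, since it would force $\phi=\phi_0+2\pi j$ on the right and $\phi=0$ on $\Gamma$.

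If $j\le-1$, the phase $-\pi-\phi(x_1,-x_2)$ has the same energy. It corresponds to the angle $\pi-\alpha$ and the integer $-j-1\ge0$. Its energy is therefore at least $\ell\mu_{\pi-\alpha}$. By (4.1), this exceeds $\ell\mu_\alpha$ when $\alpha<\pi/2$ and $\varepsilon$ is small. When $\alpha=\pi/2$, equality gives exactly the mirror image. ∎

## 6. Proof of Theorem 3

Assume $0\le h\le\frac12$. Constants in this section are universal. Let $I$ be an interval and $V$ a function on $I\times(0,\infty)$ with trace $f$, where $u=f+h\in[-1,1]$. Define the convex functional
$$F_I(V)=\frac12\int_{I\times(0,\infty)}|\nabla V|^2+\frac12\int_I\Big(\frac{(f')^2}{1-u^2}+f^2\Big).$$
Then $E_h(m)=F_{\mathbb R}(V)$ when $V$ is the Poisson extension of $m_1-h$.

We use the following facts about single walls [CM, IM2, IM3].

- Subject to $u(0)=\pm1$, the functional $F_{\mathbb R}$ has minimum $\mu_\pm$ and a unique minimiser $V^\pm$.
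- The trace $f^\pm$ is smooth and even, and $\pm f^\pm$ is nonnegative and nonincreasing in $|x|$.
- The corresponding phase has nonzero derivative at $0$.

**Tail estimates.** We first show that, uniformly in $h$,
$$|f^\pm(x)|+|(f^\pm)'(x)|\le Cx^{-2}\qquad(|x|\ge1). \tag{6.1}$$
For $x\ne0$, the function $f=f^\pm$ satisfies
$$-\frac{f''}{1-u^2}-\frac{u\,(f')^2}{(1-u^2)^2}+f+|\partial_x|f=0. \tag{6.2}$$
By monotonicity and the energy bound, $|u|\le\frac34$ for $|x|\ge k$ if $k$ is large.

The barrier $\beta=4k^2/(x^2+k^2)$ dominates $|f|$ on $[-k,k]$. It satisfies $|\beta''|+(\beta')^2\le C\beta/k^2$ and $|\partial_x|\beta\ge-\beta/k$. At a positive maximum of $|f|-\beta$, equation (6.2) would give $0\ge(1-C/k)\beta$, which is false for large $k$. So $|f|\le\beta$.

The computation in (4.3), carried out on $(x,\infty)$, gives $(\phi')^2\le f^2+f^2/(\pi x)$. This completes the proof of (6.1).

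Write $\mu_0$, $f^0$ and $V^0$ for the energy, trace and extension of the positive wall at $h=0$. Testing with $(\pm1-h)f^0$, and using lower semicontinuity and uniqueness, we see that $\mu_\pm\to\mu_0$ and $\pm f^\pm\to f^0$ locally uniformly as $h\to0$. By (6.1), the convergence also holds in $L^1$. In particular,
$$\|f^++f^-\|_1\to0. \tag{6.3}$$

**Lemma 7.** *There is $h_0>0$ such that, for $h\le h_0$, every $R>0$, and every $V$ with $u(0)=1$ and $u(2R)=-1$,*
$$F_{(0,2R)}(V)>\tfrac12(\mu_++\mu_-).$$

*Proof.* For $0<t<R$ put $X^+(t,z)=V(t,z)$ and $X^-(t,z)=V(2R-t,z)$. These functions have a common trace $q(z)$ at $t=R$.

*The case $h=0$.* By convexity, $X=\frac12(X^+-X^-)$ satisfies $2F_{(0,R)}(X)\le F_{(0,2R)}(V)$. It vanishes at $t=R$, and $X(0,0)=1$. Extend it by zero and reflect it evenly. The result differs from $V^0$, which is positive for $z>0$. Its energy therefore exceeds $\mu_0$, as required.

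*Reduction to large $R$.* Suppose the lemma fails along a sequence $h\to0$. The exchange energy is at least $\pi^2/(4R)$, so $R$ stays away from $0$. If $R$ had a finite limit point, lower semicontinuity would contradict the case $h=0$. Hence $R\to\infty$.

*Large $R$.* With $u^\pm=f^\pm+h$, define
$$B_\pm(q)=\int_0^\infty V^\pm_x(R,z)\,q(z)\,dz+\frac{(f^\pm)'(R)}{1-u^\pm(R)^2}\,q(0),$$
$$Y_\pm^2=\int_{(0,R)\times(0,\infty)}|\nabla(X^\pm-V^\pm)|^2+\int_0^R(X^\pm-V^\pm)(t,0)^2\,dt.$$
Convexity and (6.2) give
$$F_{(0,R)}(X^\pm)\ge F_{(0,R)}(V^\pm)+B_\pm\big(q-V^\pm(R,\cdot)\big)+\tfrac12Y_\pm^2.$$
There is no boundary term at $0$. Indeed, $(f^\pm)'/(1-(u^\pm)^2)=O(1/t)$, while finite exchange energy implies $(X^\pm-V^\pm)(t,0)=o(t)$.

Test (6.2) with $f^\pm$ on $(R,\infty)$. Omitting the superscripts, we get
$$-B(V(R,\cdot))=\int_{\{x>R\}}|\nabla V|^2+\int_R^\infty\Big(f^2+\frac{(1-hu)(f')^2}{(1-u^2)^2}\Big).$$
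Since $1-hu\ge\frac12$, the right-hand side is at least $F_{(R,\infty)}(V)+\frac12\int_{\{x>R\}}|\nabla V|^2$.

The functions $R\,V^+(Rx,Rz)$ converge locally in $\{z>0\}$ to a positive multiple of $z/(x^2+z^2)$. Therefore $\int_{\{x>R\}}|\nabla V^+|^2\ge cR^{-2}$. Adding the two convexity inequalities gives
$$F_{(0,2R)}(V)\ge\tfrac12(\mu_++\mu_-)+cR^{-2}+\tfrac12Y_+^2+(B_++B_-)(q). \tag{6.4}$$

It remains to bound the last term. Let $g$ be $f^+$ or $f^++f^-$. Split $g=g_1+g_2$ with a smooth cutoff at scale $R$, so that $g_1=0$ on $[R/4,2R]$ and $g_2$ is supported in $[R/8,3R]$. Denote Poisson extensions by tildes. By (6.1),
$$|\nabla\tilde g_1|\le\frac{C\|g\|_1}{(R+z)^2}\quad\text{for }R/2\le x\le R,$$
$$|\partial_x\tilde g_2|\le\frac C{R^2}\min\Big\{1,\frac1z,\frac R{z^2}\Big\},\qquad\int|\nabla\tilde g_2|^2\le CR^{-3}.$$

For $g=f^+$, these bounds show that the Dirichlet integral of $V^+$ over $\{R/2<x<R\}$ is $O(R^{-2})$. The Hardy and trace inequalities on this half-strip then give
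$$\int_0^\infty\frac{q^2}{(R+z)^2}\,dz\le\frac CR\Big(\int_{\{R/2<t<R\}}|\nabla X^+|^2+\frac1R\int_{R/2}^RX^+(t,0)^2\,dt\Big)\le\frac CR\,(Y_++R^{-1})^2.$$
For $g=f^++f^-$, the same bounds and (6.3) give
$$\int_0^\infty(R+z)^2\,|(V^+_x+V^-_x)(R,z)|^2\,dz=o(R^{-1}).$$
Finally, $X^+(\cdot,0)$ is bounded in $H^1$. Interpolation on $(R-1,R)$ gives $q(0)^2\le C(Y_++R^{-2})$.

Combining these estimates with (6.1) and Young's inequality,
$$|(B_++B_-)(q)|\le o(R^{-1})(Y_++R^{-1})+CR^{-2}(Y_+^{1/2}+R^{-1})\le\tfrac12Y_+^2+o(R^{-2}).$$
By (6.4), the inequality of the lemma holds far along the sequence. This is a contradiction. ∎

Now let $m$ have finite energy and winding number $D$. Its phase passes through $N_++N_-$ consecutive multiples of $\pi$. We can therefore choose ordered points at which $m_1$ alternates between $1$ and $-1$, taking these values $N_+$ and $N_-$ times respectively. (For $h=0$ only the total number matters, since $\mu_+=\mu_-$.)

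Cut the half-plane vertically at these points. By even reflection, each of the two unbounded pieces carries at least half the energy of the single wall at its end. By Lemma 7, each intermediate piece carries more than $\frac12(\mu_++\mu_-)$. Hence
$$E_h(m)>N_+\mu_++N_-\mu_-.$$
Placing truncated single walls far apart, as in the subadditivity proposition of [IM2], gives $\mathcal E_h(D)\le N_+\mu_++N_-\mu_-$. This proves Theorem 3. ∎
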